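\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.6cm,right=2.6cm,top=2.7cm,bottom=2.7cm]{geometry}
\usepackage{hyperref,cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bq}{\bar q}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dive}{\operatorname{div}}

\title[Radiation damping for several charges]{Radiation damping for the Maxwell--Lorentz equations with several charges}
\author{Claude}
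\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ rigid charges coupled to the Maxwell field under the Wiener condition. For $N=1$, radiation is known to drive the acceleration to $0$. We prove, for all $N$ and all masses and charges, that every finite energy solution whose particles stay at bounded distances relaxes: the accelerations tend to $0$, and the field splits in the energy norm into solitons, carried at the current velocities of the particles, and a free wave. No assumption on the distances is needed for generic charges, or for charges of one sign without external field. In all remaining cases the conclusion holds in time average. The main step is a classification of the radiationless motions of point charges: they are exactly the motions along hyperbolic algebraic curves. In particular, point charges which remain in a bounded region without colliding or radiating are at rest. This was known for two charges and had been left open for three or more.
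\end{abstract}

\maketitle

\noindent{\bf Key words:} Maxwell--Lorentz equations, radiation damping, radiationless motion, solitons, hyperbolic curves.

\noindent{\bf AMS subject classification:} 35B40, 35Q61, 78A35, 78A40, 14H50.

\tableofcontents

\section{Introduction}

\subsection{The problem and the main results}

We consider $N \ge 1$ rigid charges in $\mR^3$ interacting with the electromagnetic field $F = (E,B)$. The speed of light being $1$, the equations (the Abraham model) are
\begin{equation}\label{ML}
\left\{\begin{array}{c}
\displaystyle \partial_t E = \curl B - \sum_{i} e_i \varphi(x - q_i) \dot q_i, \qquad \partial_t B = - \curl E, \\[10pt]
\displaystyle \dive E = \sum_{i} e_i \varphi(x - q_i), \qquad \dive B = 0, \\[10pt]
\displaystyle \frac{d}{dt} \frac{m_i \dot q_i}{\sqrt{1 - |\dot q_i|^2}} = e_i \big( \varphi * E + \dot q_i \wedge (\varphi * B) - \nabla \Phi \big)(t, q_i) \quad \mbox{ for } 1 \le i \le N.
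\end{array}\right.
\end{equation}
Here $m_i > 0$ and $e_i \in \mR \setminus \{0\}$. The form factor $\varphi$ is real, smooth, radial, supported in $\{|x| \le R\}$, and has integral $1$. Throughout the paper it satisfies the Wiener condition
\begin{equation}\label{Wiener}
\hat \varphi(k) := \int_{\mR^3} \varphi(x) e^{- \ii k \cdot x} \, dx \neq 0 \quad \mbox{ for all } k \in \mR^3.
\end{equation}
The external potential $\Phi$, which may be $0$, is smooth. Its derivatives of each positive order are bounded, and each $e_i \Phi$ is bounded from below.

Initial data with $F(0) \in L^2$ and $|\dot q_i(0)| < 1$ which obey the two constraints generate a unique global solution, see e.g. \cite{KS00, BDD13}. We call it a finite energy solution. It conserves
\begin{equation}\label{energy}
\sum_i \Big( \frac{m_i}{\sqrt{1 - |\dot q_i|^2}} + e_i \Phi(q_i) \Big) + \frac12 \| F \|_{L^2}^2.
\end{equation}
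A unit charge in uniform motion with velocity $v$, $|v|<1$, carries the soliton $F_v = \varphi * (E^0_v, B^0_v)$, where
\begin{equation}\label{def-Fv}
E^0_v(x) = \frac{(1 - |v|^2) \, x}{4 \pi (|x|^2 - |v \wedge x|^2)^{3/2}}, \qquad B^0_v = v \wedge E^0_v.
\end{equation}
It acts on a second unit charge having the same velocity with the force $-\nabla W_v$, where
\begin{equation}\label{def-Wv}
W_v = \varphi * \varphi * W^0_v, \qquad W^0_v(x) = \frac{1 - |v|^2}{4 \pi (|x|^2 - |v \wedge x|^2)^{1/2}}.
\end{equation}
We denote by $U(t)$ the free Maxwell group on divergence free $L^2$ fields.

Since an accelerated charge radiates and the energy is finite, one expects that $\ddot q_i(t) \to 0$. Let us recall what has been proved. For one particle, under \eqref{Wiener} and for decaying initial fields, this was shown by Komech and Spohn \cite{KS00}, following the work of Komech, Spohn, and Kunze \cite{KSK97} on a scalar field. Imaikin, Komech, and Mauser \cite{IKM04} obtained the local convergence to a soliton. Asymptotics in the energy norm were established for a small charge \cite{IKS02, Germain08} and near the solitons \cite{IKS11}. A spinning charge at rest is treated in \cite{KK23}, and \cite{Spohn04} is a general reference. All these theorems concern $N = 1$. For $N \ge 2$, Kunze and Spohn \cite{KuS00, KuS01} derived effective equations for slow and distant charges on finite time scales. To our knowledge, the behavior as $t \to + \infty$ has remained open, even for two charges.

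The obstacle for $N \ge 2$ is interference: the waves emitted by different particles might cancel. For continuous distributions of charge this does happen \cite{Schott33, Goedecke64}. Whether it can happen for finitely many point charges is the question behind the instability of the classical atom. Marino \cite{Marino08} proved that two point charges cannot move in a bounded region without radiating, and pointed out that no such result was available for more than two charges.

In this paper we settle the question on point charges, for bounded and unbounded motions, and we deduce radiation damping for \eqref{ML}. We begin with the dynamical statement.

\begin{theorem}\label{thm1}
For every finite energy solution of \eqref{ML}, there is a divergence free $F_+ \in L^2$ such that
\[
\eps(t) := \sum_i |\ddot q_i(t)| + \Big\| F(t) - \sum_i e_i F_{\dot q_i(t)} \big(\cdot - q_i(t)\big) - U(t) F_+ \Big\|_{L^2}
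\]
satisfies
\begin{equation}\label{thm1-cl1}
\lim_{T \to + \infty} \frac1T \int_0^T \eps(t) \, dt = 0.
\end{equation}
Moreover,
\begin{equation}\label{thm1-cl2}
\lim_{t \to + \infty} \eps(t) = 0
\end{equation}
in each of the following cases:
\begin{enumerate}
\item[1)] each distance $|q_i(t) - q_j(t)|$ either is bounded on $[0, + \infty)$ or tends to $+ \infty$;
\item[2)] no two disjoint sets of particles have the same nonzero total charge;
\item[3)] $\Phi = 0$ and all the $e_i$ have the same sign.
\end{enumerate}
\end{theorem}

The condition in 2) holds outside finitely many hyperplanes in the space of charges. Cases 2) and 3) cover every system of two particles with $\Phi = 0$. For bound systems, we obtain that all internal motion dies out.

\begin{corollary}\label{cor1}
Assume that all the distances $|q_i - q_j|$ are bounded on $[0, + \infty)$. Then, for all $i$, as $t \to + \infty$,
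\[
\dot q_i - \dot q_1 \to 0 \quad \mbox{ and } \quad \nabla \Phi(q_i) + \sum_j e_j \nabla W_{\dot q_1}(q_i - q_j) \to 0.
\]
If the $q_i$ themselves are bounded, then $\dot q_i \to 0$ as well.
\end{corollary}

If $e_i \Phi \to + \infty$ at infinity for all $i$, every solution is therefore attracted by the set of electrostatic equilibria. The next statement says in particular that the classical hydrogen atom either ionizes or collapses.

\begin{corollary}\label{cor2}
Let $N = 2$ and $\Phi = 0$, and let $\varphi$ be a nonincreasing function of $|x|$. Then, for every finite energy solution, $|q_1(t) - q_2(t)|$ tends either to $0$ or to $+ \infty$.
\end{corollary}

\begin{remark}\rm
An admissible form factor for \Cref{cor2} is a multiple of $e^{-|x|^2} (\psi * \psi)$, where $\psi \in C^\infty_c(\mR^3) \setminus \{0\}$ is radial and nonincreasing.
\end{remark}

\begin{remark}\rm
Two points are not settled here. We do not prove that the velocities $\dot q_i(t)$ converge in general. We also do not know whether \eqref{thm1-cl2} can fail when none of 1), 2), 3) holds.
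\end{remark}

We now turn to point charges. Let $e_i \in \mR \setminus \{0\}$, and let $q_i \in C^2(\mR; \mR^3)$ be arbitrary trajectories with $\sup_{\mR} |\dot q_i| < 1$. For $\theta \in \mR$ and $\omega \in \mS^2$, let $\tau_i(\theta, \omega)$ be the solution of $\tau - \omega \cdot q_i(\tau) = \theta$. With $P_\omega$ the orthogonal projection onto $\omega^\perp$, set
\begin{equation}\label{def-D}
D(\theta, \omega) = \sum_i e_i P_\omega \, q_i\big(\tau_i(\theta, \omega)\big).
\end{equation}
The retarded electric field of these charges satisfies $r E(\theta + r, r \omega) \to - \partial_\theta^2 D(\theta, \omega) / (4 \pi)$ as $r \to + \infty$. Accordingly, the motion is called {\it radiationless} if $\partial_\theta^2 D = 0$ on $\mR \times \mS^2$.

\begin{definition}\label{def-hyp}
Let $\cC \subset \mC^4$ be an algebraic curve of degree $d$, possibly reducible. We call $\cC$ hyperbolic if it contains the graphs $\{(t, y_\alpha(t)); \, t \in \mR\}$ of $d$ maps $y_\alpha: \mR \to \mR^3$ with Lipschitz constants less than $1$, any two of which agree at finitely many times only.
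\end{definition}

By \Cref{lem-hyp} below, the $y_\alpha$ can be chosen real analytic. They are then called the {\it branches} of $\cC$.

\begin{theorem}\label{thm2}
A motion of point charges is radiationless if and only if
\begin{equation}\label{thm2-cl}
\sum_{i=1}^N e_i \delta_{q_i(t)} = \sum_{\alpha = 1}^d c_\alpha \delta_{y_\alpha(t)} \quad \mbox{ for all } t \in \mR,
\end{equation}
where $0 \le d \le N$, the $y_\alpha$ are the branches of a hyperbolic curve, and the $c_\alpha$ are nonzero real numbers which are equal for branches of the same irreducible component. If, in addition, the distances $|q_i - q_j|$ are bounded, then $y_\alpha(t) = b_\alpha + v t$ with $v$ independent of $\alpha$.
\end{theorem}

\begin{corollary}\label{cor3}
Consider a radiationless motion of any number of point charges which stay in a bounded region and meet at most at isolated times. Then all the charges are at rest.
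\end{corollary}

\begin{remark}\rm
Boundedness is essential. Let $b \neq 0$ and $0 < v < 1$. Two equal charges located at $(\pm \sqrt{b^2 + v^2 t^2}, 0, 0)$ are accelerated at all times, and yet they do not radiate.
\end{remark}

\subsection{Ideas of the proofs and plan of the paper}

A related difficulty appears in the work of Nguyen \cite{Nguyen21} on the KdV equation at critical lengths. There, energy leaves only through a boundary flux, which vanishes on a finite dimensional space of solutions of the linearized system. Following the power series method of Coron and Cr\'epeau \cite{CC04}, he expands the flux in powers of the amplitude. He then obtains decay by showing, through the independence of exponentials, that the quadratic term cannot vanish too.

System \eqref{ML} has the same degeneracy, even under \eqref{Wiener}. Let $\Phi = 0$ and linearize at the state where all the particles rest at the origin. Displacements $\xi_i$ with $\sum_i e_i \xi_i = 0$ produce neither charge nor current. If the first two particles are identical and $e_1 \sum_i e_i < 0$, the mode $\xi_1 = - \xi_2$ oscillates without damping. Only higher order terms of the flux can detect it.

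We use an expansion to all orders and without any smallness. Write the transverse position of the $i$-th charge in \eqref{def-D} as a complex number $w_i$. The terms of the expansion are the power sums
\[
p_n = \sum_i e_i w_i^n.
\]
An exact recursion between them shows that, in the absence of radiation, every $p_n$ is a polynomial in $\theta$. A Vandermonde determinant then forces the trajectories to be algebraic. For \Cref{thm1}, we show that the limits of clusters of particles are radiationless, and that distant clusters exchange no radiation asymptotically. In case 3), curved limits are excluded by comparing the forces at $t = + \infty$ and $t = - \infty$.

Several ingredients are classical. The use of the finite radiated energy together with \eqref{Wiener} comes from \cite{KSK97, KS00}, and the representation in \Cref{sect-field} is that of Lax and Phillips \cite{LP67}. The sufficiency in \Cref{thm2} is Newton's theorem on diameters, a case of Abel's theorem. Related identities for particles on an algebraic world line appear in \cite{KKM15}. The necessity is a converse of Abel's theorem in the spirit of \cite{Griffiths76}, with the difference that only null hyperplanes and transverse components are at our disposal. The Burgers equation behind our recursion is a known tool for such converses, see e.g. \cite{DH97}. It is also the equation of shear-free null congruences, see \cite{ANK12}. \Cref{lem-Prony} is Prony's method with a parameter.

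\medskip
Hyperbolic curves are studied in \Cref{sect-hyp} and the power sums in \Cref{sect-aux}. \Cref{thm2} and \Cref{cor3} are proved in \Cref{sect-thm2}. \Cref{sect-field} contains the estimates on the field. The proofs of \Cref{thm1} and of its corollaries occupy \Cref{sect-thm1}.

\section{Useful properties of hyperbolic curves}\label{sect-hyp}

We write $X = (t, x)$ for the points of $\mC^4$.

\begin{lemma}\label{lem-hyp}
Let $\cC$ be a hyperbolic curve of degree $d$.
\begin{enumerate}
\item[1)] The maps $y_\alpha$ in \Cref{def-hyp} can be chosen real analytic.
\item[2)] For complex $t$ with $|t|$ large, $\cC$ is the union of $d$ graphs
\begin{equation}\label{Laurent}
x = \lambda_\alpha(t) = v_\alpha t + f_\alpha(1/t),
\end{equation}
where $v_\alpha \in \mR^3$, $|v_\alpha| < 1$, and $f_\alpha$ is holomorphic near $0$.
\item[3)] For $\omega \in \mS^2$, the sum of the $d$ points where the branches meet $\{t - \omega \cdot x = \theta\}$ is an affine function of $\theta$.
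\item[4)] If all the $v_\alpha$ are equal to $v$, then all the branches have the form $b_\alpha + v t$.
\item[5)] Each branch satisfies $\int_{\mR} |\ddot y_\alpha| \, dt \le 6 d^2$.
\end{enumerate}
\end{lemma}

Note that a branch may follow two different graphs \eqref{Laurent} as $t \to + \infty$ and as $t \to - \infty$.

\begin{proof}
Let $\ell$ be either $t$ or $t - \omega \cdot x$. For all but finitely many real $\theta$, the hyperplane $\{\ell = \theta\}$ contains no component of $\cC$ and meets the given graphs at $d$ distinct real points. By B\'ezout's theorem, it meets $\cC$ nowhere else, not even at infinity. Hence $\ell$ vanishes at no point at infinity of $\cC$, which gives
\begin{equation}\label{growth}
|X| \le C (1 + |\ell(X)|) \quad \mbox{ on } \cC,
\end{equation}
and $\ell: \cC \to \mC$ is a branched covering with $d$ sheets. The sum of the points of a fiber is thus an entire function with at most linear growth. This proves 3).

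Now take $\ell = t$. Above a real $t_0$, each local component of $\cC$ has an injective parametrization $t = t_0 + s^k$, $x = \sum_{n \ge 0} g_n s^n$. The point $x$ is real whenever $s^k$ is real and small. Hence $g_n$ and $g_n e^{\ii \pi n / k}$ are both real, so that $g_n = 0$ unless $k$ divides $n$. Injectivity gives $k = 1$. Thus $\cC$ consists of $d$ analytic graphs near each real time, and continuing them along $\mR$ gives 1). The same argument in the variables $1/t$ and $x/t$, the latter being bounded by \eqref{growth}, gives 2).

Under the assumption of 4), the function $x - vt$ is bounded on $\cC$. It is therefore constant on each irreducible component.

To prove 5), fix a coordinate $j$ and let $y = y_\alpha^j$. By \eqref{growth}, $\prod_{\alpha'} (z - y^j_{\alpha'}(t))$ is a polynomial in $(t, z)$ of degree $d$. One of its irreducible factors $P$ satisfies $P(t, y(t)) = 0$ for all $t$. Suppose that $y$ is not affine and let $c \in \mR$. Then $\partial_t P + c \, \partial_z P$ is a nonzero polynomial of lower degree than $P$, and it vanishes at $(t, y(t))$ whenever $\dot y(t) = c$. By B\'ezout's theorem, $\dot y$ takes each value at most $d^2$ times. Since $|\dot y| < 1$, we get $\int_{\mR} |\ddot y| \le 2 d^2$. It remains to sum over $j$.
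\end{proof}

\section{Construction and properties of the power sums}\label{sect-aux}

In this section and the next one, $(e_i, q_i)_{1 \le i \le N}$ is a motion of point charges and $\Gamma_i \subset \mR^4$ is the graph of $q_i$. For $\zeta \in \mC$, introduce the linear forms on $\mC^4$
\[
\sigma = t + x_3, \qquad z^\pm = x_1 \pm \ii x_2, \qquad \mu_\zeta = z^+ - \zeta \sigma, \qquad \ell_\zeta = t - x_3 - \bar \zeta z^+ - \zeta z^- + |\zeta|^2 \sigma.
\]
One has
\begin{equation}\label{def-omega}
\ell_\zeta = (1 + |\zeta|^2)(t - \omega_\zeta \cdot x) \quad \mbox{ with } \quad \omega_\zeta = \frac{(2 \Re \zeta, \, 2 \Im \zeta, \, 1 - |\zeta|^2)}{1 + |\zeta|^2} \in \mS^2,
\end{equation}
and $\mu_\zeta(1, \omega_\zeta) = 0$. For $\theta \in \mR$, let $X_i(\theta, \zeta)$ be the point of $\Gamma_i$ at which $\ell_\zeta = \theta$. It depends on $(\theta, \zeta)$ in a $C^2$ way. Set
\[
w_i = \mu_\zeta(X_i) \quad \mbox{ and } \quad p_n(\theta, \zeta) = \sum_i e_i w_i^n \quad \mbox{ for } n \ge 0.
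\]

\begin{lemma}\label{lem-sums}
We have
\begin{equation}\label{Burgers}
\partial_{\bar \zeta} w_i = w_i \, \partial_\theta w_i \quad \mbox{ and } \quad \partial_\zeta w_i = \bar w_i \, \partial_\theta w_i - \sigma(X_i).
\end{equation}
If the motion is radiationless, then $p_n(\cdot, \zeta)$ and $\partial_\zeta p_n(\cdot, \zeta)$ are polynomials of degree at most $n$, for all $n \ge 0$ and $\zeta \in \mC$.
\end{lemma}

\begin{proof}
At real points, $\partial_{\bar \zeta} \ell_\zeta = - \mu_\zeta$ and $\partial_\zeta \ell_\zeta = - \bar \mu_\zeta$. All the derivatives of $X_i$ are multiples of the tangent vector of $\Gamma_i$. Differentiating $\ell_\zeta(X_i) = \theta$ therefore gives
\[
\partial_{\bar \zeta} X_i = w_i \, \partial_\theta X_i \quad \mbox{ and } \quad \partial_\zeta X_i = \bar w_i \, \partial_\theta X_i.
\]
Since $\partial_{\bar \zeta} \mu_\zeta = 0$ and $\partial_\zeta \mu_\zeta = - \sigma$, we obtain \eqref{Burgers}. The first identity in \eqref{Burgers} yields
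\begin{equation}\label{recursion}
\frac{1}{n+1} \, \partial_\theta p_{n+1} = \frac1n \, \partial_{\bar \zeta} p_n \quad \mbox{ for } n \ge 1.
\end{equation}

Assume now that the motion is radiationless. The function $p_0$ is constant. As $\mu_\zeta$ vanishes at $(1, \omega_\zeta)$, it is a linear combination of $\ell_\zeta$ and of the components of $P_{\omega_\zeta} x$. Hence $p_1$ is affine in $\theta$. Suppose that $p_n$ is a polynomial of degree at most $n$ for every $\zeta$. Its coefficients are $C^2$ in $\zeta$ by Lagrange interpolation, so $\partial_\zeta p_n$ and $\partial_{\bar \zeta} p_n$ are also polynomials of degree at most $n$. By \eqref{recursion}, $p_{n+1}$ is a polynomial of degree at most $n+1$.
\end{proof}

We next recover the $w_i$ from their power sums. By an atom of a measure we mean a point of nonzero mass.

\begin{lemma}\label{lem-Prony}
Assume that the motion is radiationless and fix $\zeta \in \mC$. Let $d$ be the largest number of atoms of the measures $\nu_\theta = \sum_i e_i \delta_{w_i(\theta, \zeta)}$, $\theta \in \mR$, and assume that $d \ge 1$. There are a finite set $\Theta \subset \mR$ and two polynomials $\Pi(\theta, w)$ and $\Xi(\theta, w)$ in $w$, whose coefficients are rational functions of $\theta$ without real poles, with the following properties. The polynomial $\Pi$ is monic of degree $d$. For $\theta \in \mR \setminus \Theta$, its roots are simple and are the atoms of $\nu_\theta$, and the mass of an atom $w$ is $\Xi(\theta, w) / \partial_w \Pi(\theta, w)$.
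\end{lemma}

\begin{proof}
Let $H(\theta) = (p_{j+k})_{0 \le j, k < d}$. If $\nu_\theta$ has $d$ atoms $u_\alpha$ with masses $c_\alpha$, then
\[
\det H(\theta) = \prod_\alpha c_\alpha \prod_{\alpha < \alpha'} (u_\alpha - u_{\alpha'})^2 \neq 0.
\]
If it has fewer atoms, then $\det H(\theta) = 0$. By \Cref{lem-sums}, $\det H$ is a polynomial. It is not identically $0$, and we let $\Theta$ be the set of its real zeros.

For $\theta \notin \Theta$, set $\Pi(\theta, w) = \prod_\alpha (w - u_\alpha)$. The relations $\int \Pi(\theta, w) w^k \, d\nu_\theta(w) = 0$, $0 \le k < d$, form a linear system for the lower coefficients of $\Pi$, with matrix $H(\theta)$ and a polynomial right-hand side. These coefficients are thus rational. They have no real pole because the $w_i$ are locally bounded. Finally, take
\[
\Xi(\theta, w) = \int \frac{\Pi(\theta, w) - \Pi(\theta, w')}{w - w'} \, d \nu_\theta(w').
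\]
The integrand is a polynomial in $(w, w')$, so the coefficients of $\Xi$ are rational without real poles. Moreover, $\Xi(\theta, u_\alpha) = c_\alpha \, \partial_w \Pi(\theta, u_\alpha)$.
\end{proof}

\section{Radiationless motions - Proof of \Cref{thm2}}\label{sect-thm2}

Let $\Gamma = \bigcup_i \Gamma_i$. For $X \in \Gamma$, let $e(X)$ be the sum of the $e_i$ such that $X \in \Gamma_i$. We call $X$ {\it charged} if $e(X) \neq 0$. Then $D(\theta, \omega)$ is the sum of $e(X) P_\omega x$ over the charged points of $\{t - \omega \cdot x = \theta\}$. Hence \eqref{thm2-cl} implies that $D$ is affine in $\theta$, by 3) of \Cref{lem-hyp} applied to each irreducible component. These components are indeed hyperbolic: each branch lies in one of them, a component of degree $d'$ contains at most $d'$ branches, and the degrees add up to $d$.

Conversely, assume that the motion is radiationless. If no point is charged, then \eqref{thm2-cl} holds with $d = 0$. Otherwise we proceed in four steps. Set $\pi_\zeta = (\ell_\zeta, \mu_\zeta): \mC^4 \to \mC^2$.

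\medskip
\noindent{\it Step 1}: For almost every $\zeta$, the map $\pi_\zeta$ is injective on $\Gamma$.

The real kernel of $\pi_\zeta$ is $\mR (1, \omega_\zeta)$. Suppose that $(t, q_i(t))$ and $(t', q_j(t'))$ are distinct and have the same image, with $t' < t$. Then $q_i(t) \neq q_j(t)$, and
\[
t - t' = |q_i(t) - q_j(t')|, \qquad \omega_\zeta = \frac{q_i(t) - q_j(t')}{t - t'}.
\]
On the open set $\{q_i \neq q_j\}$, the first equation defines $t'$ as a $C^1$ function of $t$. So $\omega_\zeta$ belongs to a fixed countable union of $C^1$ arcs, which has measure zero in $\mS^2$.

\medskip
\noindent{\it Step 2}: The charged points lie on an algebraic curve.

Fix $\zeta$ as in Step 1. The atoms of $\nu_\theta$ correspond bijectively to the charged points $X$ of $\{\ell_\zeta = \theta\}$, and their masses are the $e(X)$. In particular $1 \le d \le N$ in \Cref{lem-Prony}. Label the roots of $\Pi(\theta, \cdot)$ as continuous functions $u_1, \dots, u_d$ on $\mR$. The restriction of $\pi_\zeta$ to $\Gamma$ is continuous, proper, and injective, hence a homeomorphism onto a closed set. We can therefore define continuous curves $Y_\alpha: \mR \to \Gamma$ by
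\[
\pi_\zeta\big(Y_\alpha(\theta)\big) = \big(\theta, u_\alpha(\theta)\big).
\]
For $\theta \notin \Theta$, the $Y_\alpha(\theta)$ are distinct and are the charged points of $\{\ell_\zeta = \theta\}$. Each $Y_\alpha$ is a continuous selection among $X_1, \dots, X_N$. It is thus Lipschitz, and its derivative is almost everywhere that of some $X_i$. Consequently,
\begin{equation}\label{Y-graph}
Y_\alpha(\mR) \mbox{ is the graph of a map } \mR \to \mR^3 \mbox{ with Lipschitz constant less than } 1.
\end{equation}

Let $I$ be a component of $\mR \setminus \Theta$. On $I$, the functions $u_\alpha$, $\bar u_\alpha$, $u_\alpha'$, and $e(Y_\alpha)$ are analytic and algebraic by \Cref{lem-Prony}. For almost every $\theta \in I$, any two of the functions $w_i$, $u_\alpha$ which agree at $\theta$ have the same derivative there. Multiply the second identity in \eqref{Burgers} by $e_i w_i^{n-1}$ and sum over $i$. The uncharged points drop out, and we obtain, almost everywhere and then everywhere in $I$,
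\[
\sum_{\alpha = 1}^d e(Y_\alpha) \, u_\alpha^{n-1} \big( \bar u_\alpha u_\alpha' - \sigma(Y_\alpha) \big) = \frac1n \, \partial_\zeta p_n \quad \mbox{ for } 1 \le n \le d.
\]
This Vandermonde system is invertible, and its right-hand side is polynomial by \Cref{lem-sums}. Hence $\sigma(Y_\alpha)$ is analytic and algebraic on $I$. So is $Y_\alpha$, since $\ell_\zeta$, $\Re \mu_\zeta$, $\Im \mu_\zeta$, $\sigma$ are coordinates on $\mR^4$.

Let $\cC \subset \mC^4$ be the Zariski closure of the finitely many arcs $Y_\alpha(I)$. It is an algebraic curve, it contains every $Y_\alpha(\mR)$, and each of its irreducible components contains one of the arcs. The union of the arcs and the set of charged points differ by a finite set. Thus $\cC$ does not depend on $\zeta$.

\medskip
\noindent{\it Step 3}: The curve $\cC$ is hyperbolic.

Let $\cZ$ be the set of pairs of distinct points $X, X' \in \cC$ such that $(t - t')^2 = \sum_k (x_k - x_k')^2$. A graph as in \eqref{Y-graph} meets the light cone of a real point at most twice. So this equation does not hold identically on any product of two components of $\cC$, and $\cZ$ has dimension at most $1$. The complex planes
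\[
\ker \pi_\zeta = \big\{ z^+ = \zeta \sigma, \; t - x_3 = \zeta z^- \big\}, \qquad \zeta \in \mC,
\]
meet one another only at $0$. They consist of null vectors, because $t^2 - \sum_k x_k^2 = (t - x_3) \sigma - z^+ z^-$. The sets $\{(X, X') \in \cZ; \, \pi_\zeta(X) = \pi_\zeta(X')\}$ are thus pairwise disjoint and Zariski closed in $\cZ$, so only finitely many of them are infinite. It follows that, for all but finitely many $\zeta$, the map $\pi_\zeta$ is injective on $\cC$ outside a finite set.

For $X \in \mC^4 \setminus \{0\}$, the function $\zeta \mapsto \ell_\zeta(X)$ is a nonzero polynomial in $(\zeta, \bar \zeta)$. Hence, for almost every $\zeta$, the form $\ell_\zeta$ vanishes at none of the finitely many points at infinity of $\cC$. In this case, all but finitely many fibers of $\ell_\zeta$ on $\cC$ have exactly $\deg \cC$ points.

Choose $\zeta$ with these two properties and that of Step 1, and apply Step 2 to it. After clearing denominators, $\Pi(\ell_\zeta, \mu_\zeta)$ vanishes on the arcs $Y_\alpha(I)$, hence on $\cC$. By the injectivity of $\pi_\zeta$, all but finitely many fibers of $\ell_\zeta$ on $\cC$ have at most $d$ points. The fibers above $\mR \setminus \Theta$ contain the $d$ points $Y_\alpha(\theta)$. Therefore $\deg \cC = d$, and $\cC$ is hyperbolic by \eqref{Y-graph}.

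\medskip
\noindent{\it Step 4}: Conclusion.

On each irreducible component of $\cC$, the expression $(\Xi / \partial_w \Pi) \circ \pi_\zeta$ defines a rational function. It equals $e(X)$ along one of the arcs, and $e$ takes finitely many values. So this function is a nonzero real constant. Let $c_\alpha$ be its value on the component containing the branch $y_\alpha$. Then \eqref{thm2-cl} holds for all but finitely many $t$, and by continuity for all $t$.

If the distances $|q_i - q_j|$ are bounded, so are the distances between the branches. All the $v_\alpha$ in \eqref{Laurent} are then equal, and 4) of \Cref{lem-hyp} gives the last assertion of the theorem. \qed

\begin{proof}[Proof of \Cref{cor3}]
By \Cref{thm2} and boundedness, the $y_\alpha$ are constant. Except at isolated times, $(t, q_i(t))$ is charged, so that $q_i(t)$ is one of these finitely many constants. Since $q_i$ is continuous, it is constant.
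\end{proof}

\section{Properties of the radiated field}\label{sect-field}

From now on we fix a finite energy solution of \eqref{ML}, on which the constants may depend. By \eqref{energy},
\begin{equation}\label{apriori}
\| F(t) \|_{L^2} \le C \quad \mbox{ and } \quad |\dot q_i(t)| \le \bar v < 1 \quad \mbox{ for } t \ge 0.
\end{equation}
All the space derivatives of $\varphi * F$ are then bounded. The Maxwell equations express $\partial_t (\varphi * F)$ through these derivatives and the current. By induction, \eqref{ML} gives
\begin{equation}\label{smooth}
\sup_{t \ge 0} |q_i^{(n)}(t)| < + \infty \quad \mbox{ for all } n \ge 1.
\end{equation}
The field
\[
Z(t) = F(t) - \sum_j e_j F_{\dot q_j(t)}\big(\cdot - q_j(t)\big)
\]
is divergence free and bounded in $L^2$.

\subsection{The translation representation}

Let $a(s) = \int_{\mR^2} \varphi(s, x') \, dx'$. This function is smooth, even, and supported in $[-R, R]$, and $\hat a(\kappa) = \hat \varphi(\kappa \omega)$ for $\omega \in \mS^2$. Set
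\[
\beta(v, \omega) = \frac{P_\omega v}{1 - \omega \cdot v}, \qquad \theta_j(s, \omega) = s - \omega \cdot q_j(s),
\]
and, for $0 \le t \le + \infty$,
\begin{equation}\label{def-K}
K_{j,t}(\theta, \omega) = \int_0^t a\big(\theta - \theta_j(s, \omega)\big) \, \frac{d}{ds} \beta(\dot q_j(s), \omega) \, ds, \qquad K_t = \sum_j e_j K_{j,t}.
\end{equation}
Since $\partial_s \theta_j \ge 1 - \bar v$, only an interval of bounded length contributes to the integral. We denote by $\langle \cdot, \cdot \rangle$ and $\| \cdot \|$ the scalar product and the norm of $L^2(\mR \times \mS^2)$.

\begin{lemma}\label{lem-K}
We have $K_\infty \in L^2(\mR \times \mS^2)$, and $K_t \to K_\infty$ weakly as $t \to + \infty$. There is a divergence free $F_+ \in L^2$ such that
\begin{equation}\label{lem-K-cl}
8 \pi^2 \, \| Z(t) - U(t) F_+ \|_{L^2}^2 = \| K_\infty - K_t \|^2 \quad \mbox{ for } t \ge 0.
\end{equation}
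\end{lemma}

\begin{proof}
For a field $G = (E, B) \in L^2$ and $(\kappa, \omega) \in \mR \times \mS^2$, set
\[
\gamma[G](\kappa, \omega) = - \ii \kappa \big( P_\omega \hat E - \omega \wedge \hat B \big)(\kappa \omega), \qquad \cT G(\theta, \omega) = \frac{1}{2 \pi} \int_{\mR} \gamma[G](\kappa, \omega) \, e^{- \ii \kappa \theta} \, d \kappa.
\]
By Plancherel's theorem and the parallelogram identity, $\| \cT G \|^2 = 8 \pi^2 \| G \|_{L^2}^2$ if $G$ is divergence free. The Maxwell equations give $\gamma[U(t) G] = e^{- \ii \kappa t} \gamma[G]$ and
\[
\partial_t \big( e^{\ii \kappa t} \gamma[F(t)] \big) = \ii \kappa \, \hat a(\kappa) \sum_j e_j \, e^{\ii \kappa \theta_j(t, \omega)} P_\omega \dot q_j(t).
\]
The electric part of $F_v$ has the Fourier transform $- \ii \hat \varphi(k) \big(k - (k \cdot v) v\big) / \big(|k|^2 - (k \cdot v)^2\big)$, whence $\gamma[F_v] = \hat a(\kappa) \beta(v, \omega)$. It follows that
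\[
\partial_t \big( e^{\ii \kappa t} \gamma[Z(t)] \big) = - \hat a(\kappa) \sum_j e_j \, e^{\ii \kappa \theta_j(t, \omega)} \frac{d}{dt} \beta(\dot q_j(t), \omega),
\]
that is,
\begin{equation}\label{Duhamel}
\cT U(-t) Z(t) = \cT Z(0) - K_t.
\end{equation}
In particular $\| K_t \|$ is bounded. Moreover, $K_t = K_\infty$ for $\theta \le (1 - \bar v) t - C$. This gives the first two assertions. By \eqref{Duhamel}, $U(-t) Z(t)$ has a weak limit $F_+$, and $\cT F_+ = \cT Z(0) - K_\infty$. Identity \eqref{lem-K-cl} follows.
\end{proof}

The next lemma measures the influence of a distant particle.

\begin{lemma}\label{lem-far}
Let $\chi \in C^\infty_c(\mR)$. There is $C > 0$ such that, for all $\psi \in C^2(\mS^2; \mR^3)$, $s \ge 0$, $x \in \mR^3$, and $0 \le t \le + \infty$,
\[
\big| \big\langle K_{j,t}, \, \chi(\theta - s + \omega \cdot x) \psi(\omega) \big\rangle \big| \le \frac{C \| \psi \|_{C^2}}{1 + |x - q_j(s)|}.
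\]
\end{lemma}

\begin{proof}
The test function has compact support, so we may assume that $t$ is finite. Let $h(u) = \int a(\theta + u) \chi(\theta) \, d\theta$, with support in $[-R', R']$. Write $\tau = s - s'$ and $y = x - q_j(s')$. After an integration by parts in \eqref{def-K}, the scalar product becomes
\begin{equation}\label{far-p1}
\Big[ \int_{\mS^2} h(\tau - \omega \cdot y) \, \beta(\dot q_j(s'), \omega) \cdot \psi \, d\omega \Big]_{s' = 0}^{s' = t} + \int_0^t \int_{\mS^2} h'(\tau - \omega \cdot y) \, P_\omega \dot q_j(s') \cdot \psi \, d\omega \, ds'.
\end{equation}
For $f \in C^2(\mS^2)$, polar coordinates with axis $y$ give
\[
\int_{\mS^2} h(\tau - \omega \cdot y) f \, d\omega = \int_{-1}^1 h(\tau - c |y|) \tilde f(c) \, dc \quad \mbox{ with } \quad \| \tilde f \|_{W^{1, \infty}(-1,1)} \le C \| f \|_{C^2}.
\]
This integral is at most $C \| f \|_{C^2} / (1 + |y|)$ in absolute value. Replacing $h$ by $h'$, and integrating by parts in $c$ when $|y| \ge 1$, we get
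\begin{equation}\label{far-p2}
\Big| \int_{\mS^2} h'(\tau - \omega \cdot y) f \, d\omega \Big| \le C \| f \|_{C^2} \left( \frac{\mathbf{1}_{\{ ||\tau| - |y|| \le R' \}}}{1 + |y|} + \frac{1}{(1 + |y|)^2} \right).
\end{equation}
Both integrals vanish unless $|\tau| \le |y| + R'$. Let $\delta = |x - q_j(s)|$. Since $\big| |y| - \delta \big| \le \bar v |\tau|$, this condition implies
\[
|\tau| \le C (1 + \delta) \quad \mbox{ and } \quad 1 + \delta \le C (1 + |y|).
\]
Finally, the functions $s' \mapsto s' \pm |x - q_j(s')|$ increase at a rate at least $1 - \bar v$. So the indicator in \eqref{far-p2} is supported on a set of $s'$ of bounded measure. Inserting these bounds in \eqref{far-p1} yields the conclusion.
\end{proof}

We can now bound the remainder by averages of the accelerations. Set
\[
g(t) = \sum_i |\ddot q_i(t)| \quad \mbox{ and } \quad M(t) = \sup_{T \ge 1} \frac1T \int_t^{t+T} g(s) \, ds.
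\]

\begin{lemma}\label{lem-rem}
We have $\| K_\infty - K_t \|^2 \le C M(t) + o(1)$ as $t \to + \infty$.
\end{lemma}

\begin{proof}
Write $\| K_\infty - K_t \|^2 = \langle K_\infty - K_t, K_\infty \rangle - \langle K_\infty - K_t, K_t \rangle$. The first term tends to $0$ by \Cref{lem-K}. With $\psi_{i,s}(\omega) = \frac{d}{ds} \beta(\dot q_i(s), \omega)$, we have
\begin{equation}\label{rem-p1}
\langle K_\infty - K_t, K_t \rangle = \sum_{i,j} e_i e_j \int_t^\infty \big\langle K_{j,t}, \, a\big(\theta - s + \omega \cdot q_i(s)\big) \psi_{i,s}(\omega) \big\rangle \, ds.
\end{equation}
Fix $i, j$ and let $\delta = |q_i - q_j|$. By \Cref{lem-far}, the integrand is bounded by $C |\ddot q_i(s)| / (1 + \delta(s))$. If it is not zero, there is $s' \in [0, t]$ such that
\[
s - s' \le |q_i(s) - q_j(s')| + 2R \le \min \{ \delta(t), \delta(s) \} + \bar v (s - s') + 2R.
\]
Then $s - t \le C (1 + \min \{\delta(t), \delta(s)\})$. As $\delta(t) \le \delta(s) + 2 (s - t)$, we also get $1 + \delta(t) \le C (1 + \delta(s))$. The corresponding term of \eqref{rem-p1} is therefore bounded by
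\[
\frac{C}{1 + \delta(t)} \int_t^{t + C (1 + \delta(t))} |\ddot q_i(s)| \, ds \le C M(t). \qedhere
\]
\end{proof}

\subsection{Retarded fields}

We recall some standard formulas, see e.g. \cite[Chapter 2]{Spohn04}. Let $q: \mR \to \mR^3$ satisfy $|\dot q| \le \bar v$ and have bounded acceleration. Given $(t,x)$, let $t'$ solve $t - t' = |x - q(t')|$, and set $r = t - t'$, $n = (x - q(t'))/r$, and $v = \dot q(t')$. The Li\'enard--Wiechert field $F^{\rm ret}[q]$ of a unit point charge is given by
\begin{equation}\label{LW}
E = \frac{(1 - |v|^2)(n - v)}{4 \pi (1 - n \cdot v)^3 r^2} + \frac{n \wedge \big( (n - v) \wedge \ddot q(t') \big)}{4 \pi (1 - n \cdot v)^3 r}, \qquad B = n \wedge E.
\end{equation}
For $q(t) = vt$, it equals $(E^0_v, B^0_v)(x - vt)$. Set $\cF[q] = \varphi * \varphi * F^{\rm ret}[q]$. Since $r$ is comparable to $|x - q(t)|$,
\begin{equation}\label{cF-far}
|\cF[q](t,x)| \le \frac{C}{1 + |x - q(t)|}.
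\end{equation}
Differentiating the retarded potentials of the charge density $(\varphi * \varphi)(x - q(t))$, one also has
\begin{equation}\label{cF-near}
\cF[q](t,x) = \int_{\mR^3} \Psi\big( x - y - q(t - |y|), \, \dot q(t - |y|), \, \ddot q(t - |y|) \big) \, \frac{dy}{|y|},
\end{equation}
where $\Psi$ is a fixed smooth function which vanishes when its first argument has norm at least $2R$. Only the ball $|y| \le (|x - q(t)| + 2R)/(1 - \bar v)$ contributes to \eqref{cF-near}.

Extend each $q_j$ to negative times by $q_j(t) = q_j(0) + t \dot q_j(0)$. Uniqueness for the Maxwell equations gives
\begin{equation}\label{F-decomp}
\varphi * F(t) = \varphi * U(t) Z(0) + \sum_j e_j \cF[q_j](t, \cdot) \quad \mbox{ for } t \ge 0.
\end{equation}
The first term on the right tends to $0$ in $L^\infty$ as $t \to + \infty$. This is the usual dispersive decay when the Fourier transform of $Z(0)$ belongs to $C^\infty_c(\mR^3 \setminus \{0\})$, and the general case follows by density.

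\section{Decay of the accelerations - Proof of \Cref{thm1}}\label{sect-thm1}

We first describe the limits of the solution near a given particle. The theorem and its corollaries are then derived from this description.

\subsection{Two key lemmas}

Fix $i$ and $t_n \to + \infty$, and set $x_n = q_i(t_n)$. Along a subsequence, each $q_j(t_n) - x_n$ either converges or tends to infinity. Let $S \ni i$ be the set of indices of the first kind. By \eqref{smooth}, we may also assume that
\[
q_j(t_n + \cdot) - x_n \to \bq_j \mbox{ in } C^\infty_{\rm loc}(\mR) \mbox{ for } j \in S, \qquad \nabla \Phi(x_n + \cdot) \to G \mbox{ locally uniformly}.
\]
We call $(\bq_j)_{j \in S}$ a {\it limit cluster}. By \eqref{cF-far}, \eqref{cF-near}, and \eqref{F-decomp}, it satisfies
\begin{equation}\label{limit-eq}
\frac{d}{dt} \frac{m_j \dot{\bq}_j}{\sqrt{1 - |\dot{\bq}_j|^2}} = e_j \big( \bar E + \dot{\bq}_j \wedge \bar B - G \big)(t, \bq_j), \quad \mbox{ where } (\bar E, \bar B) = \sum_{l \in S} e_l \cF[\bq_l].
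\end{equation}

\begin{lemma}\label{lemK}
Every limit cluster is a radiationless motion of point charges. Let $y_\alpha$ and $c_\alpha$ be associated with it by \Cref{thm2}. Then each $\bq_j$ either is affine or is one of the $y_\alpha$. Moreover, for any trajectory $y$, the sum of the $e_j$ such that $\bq_j = y$ is $c_\alpha$ if $y = y_\alpha$, and is $0$ if $y$ is not a branch.
\end{lemma}

\begin{proof}
{\it Step 1}: Absence of radiation. Let $\chi \in C^\infty_c(\mR)$ and $\psi \in C^2(\mS^2; \mR^3)$. Since $K_\infty \in L^2$ and $t_n - \omega \cdot x_n \to + \infty$ uniformly in $\omega$,
\[
\big\langle K_\infty, \, \chi(\theta - t_n + \omega \cdot x_n) \psi(\omega) \big\rangle \to 0.
\]
By \Cref{lem-far}, the same holds for $K_{j, \infty}$ when $j \notin S$. Let $\bar D$ be defined by \eqref{def-D} for the limit cluster. Passing to the limit in \eqref{def-K} and taking $s - \omega \cdot \bq_j(s)$ as the integration variable, we find
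\[
\sum_{j \in S} e_j K_{j, \infty}(\theta + t_n - \omega \cdot x_n, \omega) \to (a * \partial_\theta^2 \bar D)(\theta, \omega) \quad \mbox{ locally uniformly}.
\]
Hence $a * \partial_\theta^2 \bar D = 0$. The function $\partial_\theta^2 \bar D(\cdot, \omega)$ is bounded, and $\hat a$ is smooth and has no real zero by \eqref{Wiener}. Taking Fourier transforms gives $\partial_\theta^2 \bar D = 0$.

\medskip
\noindent{\it Step 2}: The individual trajectories. Suppose that two particles with charges of opposite signs coincide on an interval. They have the same acceleration there. By \eqref{limit-eq}, their accelerations are also a positive and a negative multiple of one vector. So these accelerations vanish.

Let $O$ be the complement of the union of the boundaries of the closed sets $\{\bq_j = \bq_l\}$. It is open and dense in $\mR$. If $t \in O$ and $\ddot{\bq}_j(t) \neq 0$, then all the particles located at $\bq_j(t)$ at time $t$ have charges of the same sign. By \eqref{thm2-cl}, $\bq_j(t)$ is one of the $y_\alpha(t)$. By continuity, this is true for all $t$ such that $\ddot{\bq}_j(t) \neq 0$.

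Assume that $\bq_j$ is not affine. Distinct branches meet at finitely many times only, so $\bq_j$ coincides with a non-affine branch $y_\alpha$ on some open interval. Take this interval maximal, and suppose that it has a finite endpoint $t_0$. At $t_0$, the smooth function $\ddot{\bq}_j$ has the Taylor series of $\ddot y_\alpha$, which is not zero. Thus $\ddot{\bq}_j \neq 0$ in a punctured neighborhood of $t_0$, and $\bq_j$ follows a single branch just beyond $t_0$. This branch has the same Taylor series as $y_\alpha$ at $t_0$, so it is $y_\alpha$. This contradicts maximality. Hence $\bq_j = y_\alpha$ on $\mR$.

All the $\bq_j$ and $y_\alpha$ are now analytic, so two distinct ones meet only at isolated times. Evaluating \eqref{thm2-cl} at any other time gives the last assertion.
\end{proof}

The second lemma uses that the Coulomb force is odd, whereas the expansions \eqref{Laurent} are the same at both ends of the time axis.

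\begin{lemma}\label{lem-balance}
Let $\Phi = 0$ and consider a limit cluster. Let $\lambda_\alpha$ and $v_\alpha$ be given by \eqref{Laurent} for its hyperbolic curve, and let $\tilde c_\alpha$ be the coefficient in \eqref{thm2-cl} of the irreducible component containing $\lambda_\alpha$. There are numbers $k_{\alpha \alpha'} > 0$ such that
\begin{equation}\label{balance}
\sum_{\alpha': \, v_{\alpha'} \neq v_\alpha} \tilde c_{\alpha'} \, k_{\alpha \alpha'} \, (v_\alpha - v_{\alpha'}) = 0 \quad \mbox{ for every } \alpha.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\alpha$, write $v = v_\alpha$, and set, for real $t$ with $|t|$ large,
\[
\Lambda(t) = (\bar E + \dot \lambda_\alpha \wedge \bar B)\big(t, \lambda_\alpha(t)\big).
\]
By \Cref{lemK}, some particle follows $\lambda_\alpha$ as $t \to + \infty$, and some particle follows it as $t \to - \infty$. Since $\ddot \lambda_\alpha = O(|t|^{-3})$, equation \eqref{limit-eq} gives
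\begin{equation}\label{bal-p1}
\Lambda(t) = O(|t|^{-3}) \quad \mbox{ as } t \to \pm \infty.
\end{equation}
By \Cref{lemK} again, $(\bar E, \bar B) = \sum_{\alpha'} c_{\alpha'} \cF[y_{\alpha'}]$. At each end of the time axis, the branches correspond bijectively to the $\lambda_{\alpha'}$, and the branch following $\lambda_{\alpha'}$ has the coefficient $\tilde c_{\alpha'}$. We compute the contribution of this branch to $\Lambda$. Write $v' = v_{\alpha'}$ and $s = 1/t$.

\medskip
\noindent{\it Case 1}: $v' = v$. In \eqref{cF-near} with $x = \lambda_\alpha(t)$, the variable $y$ stays in a fixed ball, so that the branch may be replaced by $\lambda_{\alpha'}$. The first argument of $\Psi$ is
\[
v |y| - y + f_\alpha(s) - f_{\alpha'}\Big( \frac{s}{1 - s |y|} \Big).
\]
The other two arguments and $\dot \lambda_\alpha(t)$ are likewise smooth in $s$ near $0$. The contribution is thus one and the same smooth function of $s$ for both signs of $s$.

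\medskip
\noindent{\it Case 2}: $v' \neq v$. Let $x = vt + O(1)$. The retarded time $t'$ of $(t, x)$ on the branch satisfies $0 \le t - t' \le \bar v (|t| + |t'|) + C$. So $t'$ has the sign of $t$, and $|t'|$ is comparable to $|t|$. At such times the branch has position $v' t' + O(1)$, velocity $v' + O(t^{-2})$, and acceleration $O(|t|^{-3})$. By \eqref{LW}, its field at $(t,x)$ is
\[
(E^0_{v'}, B^0_{v'})\big( (v - v') t \big) + O(|t|^{-3}).
\]
The same then holds after convolution with $\varphi * \varphi$. By \eqref{def-Fv},
\[
E^0_{v'}\big((v - v') t\big) = s |s| \, k_{\alpha \alpha'} (v - v') \quad \mbox{ for some } k_{\alpha \alpha'} > 0.
\]
Moreover,
\[
(v - v') + v \wedge \big( v' \wedge (v - v') \big) = A (v - v'), \quad \mbox{ where } A = (1 - |v|^2) I + v \otimes v.
\]

\medskip
Let $V$ be the left-hand side of \eqref{balance}. The two cases and \eqref{bal-p1} yield a function $\phi$, smooth near $0$, such that
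\[
\phi(s) + s |s| A V = O(|s|^3) \quad \mbox{ as } s \to 0^\pm.
\]
Taylor's formula gives $\phi''(0)/2 + AV = 0$ and $\phi''(0)/2 - AV = 0$. Since $A$ is invertible, $V = 0$.
\end{proof}

\subsection{Proof of \Cref{thm1}}

Let $F_+$ be given by \Cref{lem-K}. By \eqref{lem-K-cl} and \Cref{lem-rem},
\begin{equation}\label{thm1-p1}
\eps(t) \le g(t) + C M(t)^{1/2} + o(1).
\end{equation}

We first establish \eqref{thm1-cl1}. By \Cref{lemK} and 5) of \Cref{lem-hyp}, every trajectory of a limit cluster satisfies $\int_{\mR} |\ddot{\bq}_j| \le 6 N^2$. Hence
\[
\limsup_{t \to + \infty} \int_t^{t + T} g(s) \, ds \le 6 N^3 \quad \mbox{ for every } T \ge 1.
\]
As $T$ is arbitrary, the time averages of $g$ tend to $0$. Cutting long intervals into pieces of length $T$, we also obtain, for fixed $T$ and large $t$,
\[
M(t) \le \int_t^{t + T} g(s) \, ds + \frac{2 (6 N^3 + 1)}{T}.
\]
The time averages of the first term on the right tend to $0$. Letting $T \to + \infty$, we see that those of $M$ tend to $0$ as well. Assertion \eqref{thm1-cl1} follows from \eqref{thm1-p1} and the Cauchy--Schwarz inequality.

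To obtain \eqref{thm1-cl2}, it is enough to show that all the branches associated with any limit cluster are affine. Indeed, \Cref{lemK} then gives $\ddot{\bq}_i(0) = 0$ for every choice of $i$ and $(t_n)$. Thus $g(t) \to 0$ and $M(t) \to 0$, and \eqref{thm1-p1} applies.

\medskip
\noindent{\it Case 1}. For $j, l \in S$, the distance $|q_j - q_l|$ does not tend to infinity, so it is bounded. Then $|\bq_j - \bq_l|$ is bounded on $\mR$, and the branches are affine by \Cref{thm2}.

\medskip
\noindent{\it Case 2}. An irreducible component of degree at least $2$ has two distinct branches with the same nonzero coefficient. By \Cref{lemK}, they carry two disjoint sets of particles with the same nonzero total charge, which is excluded. So all the components are lines.

\medskip
\noindent{\it Case 3}. All the $\tilde c_\alpha$ have the same sign. Choose $\alpha$ with $|v_\alpha|$ maximal. Then $v_\alpha \cdot (v_\alpha - v_{\alpha'}) > 0$ whenever $v_{\alpha'} \neq v_\alpha$, so the sum in \eqref{balance} must be empty. The branches are affine by 4) of \Cref{lem-hyp}. \qed

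\subsection{Proofs of \Cref{cor1,cor2}}

Assume that all the distances are bounded. Every limit cluster contains all the particles, and its trajectories are affine by case 1) of \Cref{thm1}. As their distances are bounded, $\bq_j(t) = b_j + vt$ with a common $v$, and $v = 0$ if the $q_j$ are bounded. We have $E^0_v + v \wedge B^0_v = - \nabla W^0_v$. Hence \eqref{limit-eq} at $t = 0$ reads
\begin{equation}\label{equilibrium}
G(b_j) + \sum_l e_l \nabla W_v(b_j - b_l) = 0 \quad \mbox{ for all } j.
\end{equation}
Every sequence $t_n \to + \infty$ has a subsequence which produces a limit cluster, so \Cref{cor1} follows.

Suppose now that the conclusion of \Cref{cor2} fails. By continuity, $|q_1(t_n) - q_2(t_n)|$ has a limit in $(0, + \infty)$ for some $t_n \to + \infty$. We get a limit cluster with two distinct trajectories. By \Cref{lemK}, these are the two branches of its curve. By \eqref{balance}, their asymptotic velocities are equal. Thus $\bq_j(t) = b_j + vt$ with $b_1 \neq b_2$, by 4) of \Cref{lem-hyp}. Since $G = 0$ and $W_v$ is even, \eqref{equilibrium} gives $\nabla W_v(b_1 - b_2) = 0$.

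Choose orthonormal coordinates in which $v$ lies on an axis. Then $W^0_v$ is even in each $x_k$ and strictly decreasing in $|x_k|$. The function $\eta = \varphi * \varphi$ is radial and nonincreasing. Denote by $y^*$ the reflection of $y$ in $\{y_k = 0\}$. For $x_k > 0$, we have
\[
\partial_k W_v(x) = \int_{y_k > 0} \partial_k \eta(y) \big( W^0_v(x - y) - W^0_v(x - y^*) \big) \, dy < 0.
\]
By symmetry, $\nabla W_v$ vanishes only at $0$. This contradicts $b_1 \neq b_2$. \qed

\end{document}
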